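\documentclass[10pt]{article}
\usepackage[a4paper,centering,vscale=0.75,hscale=0.7]{geometry}
\usepackage{mathtools,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiterX\ip[2]{\langle}{\rangle}{#1,#2}
\numberwithin{equation}{section}

\title{Reversibility and Gibbs property of invariant measures\\
for the $\Phi^4_3$ equation in infinite volume}
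\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every invariant measure of the stochastic quantization
equation for the $\Phi^4$ field on $\R^3$ is reversible, and is a limit of
finite-volume lattice Gibbs measures with random boundary conditions. The
coupling constant and the mass are arbitrary, and no translation invariance
is assumed. It follows that ergodic invariant measures are mixing and that
time-periodic laws are stationary. The proof combines a bound on the local
entropy production, uniform in the ultraviolet cutoff, with an $L^1$
comparison principle for the linearized flow.
\end{abstract}

\section{Introduction}
We are concerned with the stationary states of the dynamical $\Phi^4_3$
model on the whole space, formally written as
\begin{equation}\label{eq:0}
\partial_tX=\Delta X-\lambda X^3+(\infty-m)X+\sqrt2\,\xi,
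\qquad (t,x)\in\R_+\times\R^3.
\end{equation}
Here $\lambda>0$ and $m\in\R$ are fixed, $\xi$ is a space-time white noise,
and $\infty$ stands for the usual mass renormalization (see
\S\ref{sec:set}). Parisi and Wu \cite{PaW} proposed such equations as a way
to sample Euclidean field measures. In infinite volume the proposal raises
the question whether the dynamics has stationary states other than the
equilibrium ones, that is, states sustaining a nonzero probability current.
We show that it has none, for all values of $\lambda$ and $m$.

The Markov process associated to \eqref{eq:0} was constructed by Duch,
Hairer, Yi and Zhao \cite{DHYZ}, who proved that its invariant measure is
unique at small coupling. Peroni and Weber \cite{PW} recently extended
uniqueness to the whole regime of bounded susceptibility, following the
two-dimensional work \cite{BDW}. These arguments rest on exponential
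relaxation to a single equilibrium, hence they do not reach the critical
point or the low-temperature phase, whose existence is known \cite{CGW}. The
properties of invariant measures at low temperature, and their relation with
Gibbs measures, are left open in \cite[Remark~1.6 and \S1.1]{DHYZ}. For a
class of SPDEs on the real line that relation is established in \cite{BDV}.

For lattice systems the question is classical. Stationary measures are known
to be Gibbs if they are translation invariant, or if the dimension is at
most two: see Holley \cite{Ho} and Holley and Stroock \cite{HoS} for Ising
spins, and \cite{Fr,BRW} for diffusions. The method of \cite{HoS} bounds the
entropy production in a cube of side $R$ in $\Z^d$ by a multiple of
$R^{d-2}$. Two difficulties arise in applying it to \eqref{eq:0}. First, the
flux of entropy through the boundary is estimated bond by bond, with
constants that diverge in the continuum limit. Second, in dimension three
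the resulting bound does not force the entropy production to vanish.

We overcome the first difficulty by eroding the cube one site at a time, in
a random order. The flux is then controlled by increments of the local
entropy in a scale-invariant way. For the second we use that the linearized
flow preserves positivity. If the current is nonzero near the origin, then
its absolute value has a pairing bounded below with the gradient of $P_tg$,
for a suitable increasing observable $g$ and all $t$. This gradient is
essentially supported in a cube of side $t\log t$, so its squared norm must
be at least of order $(t\log t)^{-1}$. But by It\^o's formula the squared
norm is integrable in time, a contradiction.

\smallskip

The text is organized as follows. Section~\ref{sec:set} describes the
equation and its approximations. Section~\ref{sec:prelim} records the
correlation inequalities and a priori bounds that we take from the
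literature. In Section~\ref{sec:aux} we prove two functional inequalities
that are uniform in the boundary condition, as well as a propagation
estimate with range $t\log t$. (The range $t^n$, $n>1$, obtained in
\cite[Theorem~1.4]{PW} would not suffice here.) Section~\ref{sec:ent}
contains the estimates on the entropy production and on the current. The
main results are in Section~\ref{sec:inv}: the dynamics becomes reversible
in time average, uniformly in the initial law (Theorem~\ref{thm:asym}), and
every invariant measure is reversible (Theorem~\ref{thm:rev}) and is a limit
Gibbs state (Theorem~\ref{thm:gibbs}).

\section{Setting and well-posedness}\label{sec:set}

\subsection{Notation}
For $L\in2^\N$ let $\T_L=(\R/L\Z)^3$. Distributions on $\T_L$ are identified
with periodic distributions on $\R^3$. Distances are taken in the supremum
norm, and $Q_r$ is the set of points at distance at most $r$ from the
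origin, in $\R^3$, in $\T_L$, or in a lattice, according to the context.

We denote by $\cC$ the set of cylindrical functions
\[
f(\phi)=\hat f\bigl(\ip{\phi}{\psi_1},\dots,\ip{\phi}{\psi_k}\bigr),
\qquad \hat f\in C_b^\infty(\R^k),\quad \psi_i\in C_c^\infty(\R^3),
\]
and by $\cC_\uparrow$ the subset of those with $\psi_i\ge0$ and
$\partial_i\hat f\ge0$ for all $i$. Let $\kappa=10^{-4}$. The space $E_L$ is
the closure of the smooth functions in $C^{-1/2-\kappa}(\T_L)$, and $E$ is
the closure of $C_c^\infty(\R^3)$ in the space $C^{-1/2-\kappa}(\R^3)$ with
weight $(1+\abs{x})^{-\kappa}$.

Constants $C,c>0$ may depend on $\lambda$, $m$ and on the cylindrical
observables under consideration. Unless indicated, they do not depend on
the volume, on the regularization, or on the initial law.

\subsection{The equation}
Let $\xi_\delta$ be the convolution of $\xi$ with a smooth, compactly
supported space-time mollifier at parabolic scale $\delta$. On $\T_L$,
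equation \eqref{eq:0} is defined as the limit of
\begin{equation}\label{eq:moll}
\partial_tX^\delta=\Delta X^\delta-\lambda(X^\delta)^3
+\bigl(6\lambda c_1(\delta)-36\lambda^2c_2(\delta)-m\bigr)X^\delta
+\sqrt2\,\xi_\delta,
\end{equation}
where $c_1(\delta)=k_1/\delta+O(1)$ and
$c_2(\delta)=k_2\log(1/\delta)+O(1)$ are the constants of \cite{Hai}.

\begin{thm}\label{thm:WP}
\begin{itemize}
\item[(a)] For every initial datum in $E_L$, $X^\delta$ converges in
probability to a global solution $X$, which depends continuously on the
datum \cite{Hai,MW}. Its unique invariant measure $\mu_L$ has full support
in $E_L$ \cite[Corollary~1.13]{HSch}.
\item[(b)] For every $\psi\in C_c^\infty(\R^3)$ there are $c,C>0$ such that
$\int\exp(c\ip{\phi}{\psi}^4)\,d\mu_L\le C$ for all large $L$
\cite[Theorem~1.1]{HSt}.
\item[(c)] Equation \eqref{eq:0} on $\R^3$ defines a Markov process $X$ in
$E$, continuous in the initial datum and in $t>0$, with Feller semigroup
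$(P_t)$. If the datum is in $C_c^\infty(\R^3)$, the solution on $\T_L$ with
periodized datum and noise converges to $X_t$ in probability as
$L\to\infty$, for every $t>0$ \cite[Theorem~2.5]{DHYZ}.
\end{itemize}
\end{thm}

The cited papers use various normalizations, which are related by
rescalings and by finite shifts of the mass (cf.\ \cite[\S1]{PW}). In
particular, the mass used on $\T_L$ may differ from $m$ by a quantity that
vanishes as $L\to\infty$. All our estimates are uniform for $m$ in a bounded
set, so this plays no role.

\subsection{Lattice approximation}
For $\eps\in2^{-\N}$ let $\Lambda=(\eps\Z/L\Z)^3$, and write $x\sim y$ for
nearest neighbours. Functions on $\Lambda$ are identified with functions on
$\T_L$ that are constant on lattice cells. This determines the scalar
product $\ip{\phi}{\psi}=\eps^3\sum_x\phi_x\psi_x$, its norm $\norm{\cdot}$,
the $L^p$ norms, and the volume $\abs{S}=\eps^3\#S$ of $S\subseteq\Lambda$.
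The corresponding gradient is $D_x=\eps^{-3}\partial/\partial\phi_x$. Set
\[
U(\phi)=\frac12\ip{\phi}{-\Delta_\eps\phi}+\frac\lambda4\ip{\phi^4}{1}
+\frac a2\norm{\phi}^2,\qquad \mu^\eps(d\phi)\propto e^{-U(\phi)}\,d\phi,
\]
where $\Delta_\eps$ is the nearest-neighbour Laplacian, and consider
\begin{equation}\label{eq:lat}
dX^\eps=-DU(X^\eps)\,dt+\sqrt2\,dW^\eps,
\end{equation}
with $dW^\eps$ obtained by averaging $\xi$ over the cells.

\begin{thm}[{\cite[Theorem~1.1]{HM}, \cite[Theorem~2.2]{HSt}}]\label{thm:lat}
There is a choice of counterterm
$a=-k_1'\lambda/\eps+k_2'\lambda^2\log(1/\eps)+O(1)$ such that, for fixed
$L$ and $\eps\to0$, $\mu^\eps$ converges weakly to $\mu_L$ on $E_L$.
Moreover, if the initial data are independent of the noise and converge
almost surely in $E_L$, then $X^\eps_t\to X_t$ in probability, in the sense
of distributions, for every $t>0$.
\end{thm}

The term $O(1)$ is uniform in $L$. The semigroup $P^\eps$ of \eqref{eq:lat}
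is symmetric on $L^2(\mu^\eps)$, with Dirichlet form
$\int\norm{Df}^2\,d\mu^\eps$. Call a function \emph{regular} if it is
smooth, bounded and Lipschitz, with higher derivatives of polynomial growth.
Since $U$ is a polynomial with Hessian bounded below, $P^\eps_t$ preserves
regular functions (see, e.g., \cite[Chapter~1]{Ce}). This justifies the
finite-dimensional differentiations and integrations by parts below.

\section{Preliminaries}\label{sec:prelim}

\subsection{Correlation inequalities}
For $S\subseteq\Lambda$, $s\ge0$ and $b\in\R^S$, define a probability
measure on $\R^S$ by
\[
\gamma_S^{s,b}(d\phi)\propto
\exp\Bigl(-U(\phi)-\frac s2\norm{\phi}^2+\ip{b}{\phi}\Bigr)\,d\phi,
\]
where elements of $\R^S$ are extended by zero. The conditional laws of
$\mu^\eps$ given the field outside $S$ are of the form $\gamma_S^{0,b}$. Let
$M_S^s(b)$ be the mean of $\gamma_S^{s,b}$ and $\Sigma_S^s(b)$ its
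covariance operator, which is the derivative of $M_S^s$ at $b$. Inequalities
and absolute values of vectors and matrices are understood entrywise.

\begin{thm}\label{thm:corr}
Let $0\le s'\le s$ and $b,b'\in\R^S$. Then
\begin{itemize}
\item[(a)] $0\le\Sigma_S^s(b)\le\Sigma_S^s(0)\le\Sigma_\Lambda^{s'}(0)$ on
$S\times S$;
\item[(b)] $\abs{M_S^s(b)-M_S^s(b')}\le2M_S^s(\abs{b-b'}/2)$;
\item[(c)] $M_S^s(b)\le M_\Lambda^{s'}(b)$ on $S$ if $b\ge0$;
\item[(d)] $\Sigma_S^s(b')\le\Sigma_S^s(b)$ if $0\le b\le b'$.
\end{itemize}
\end{thm}

For Ising ferromagnets, Ding, Song and Sun \cite[Theorem~1.1 and
Corollary~1.3]{DSS} prove the middle inequality in (a), as well as
$M(g+h)-M(g-h)\le2M(h)$ for all $g$ and all $h\ge0$. The latter gives (b)
because $M$ is increasing. The other assertions are the FKG, Griffiths and
GHS inequalities. All of them pass to $\phi^4$ spins by the approximation of
Simon and Griffiths \cite{SG}.

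Let $\chi_s$ be the constant $\Sigma_\Lambda^s(0)1$. By (a) and symmetry,
$\Sigma_S^s(b)$ has norm at most $\chi_s$ on every $L^q$, $1\le q\le\infty$.
For fixed $L$ and any mass, $\chi_0$ is bounded as $\eps\to0$ (see
\cite{GH} and \cite[\S1]{BD}). We also need a bound that is uniform in $L$.

\begin{thm}[{\cite[Proposition~4.1]{BD}}]\label{thm:BD}
There exist $s_*\ge1$ and an integrable function $p$ on $[s_*,\infty)$,
independent of $\eps$ and $L$, such that
\[
\norm[\big]{\Sigma_\Lambda^s(0)-(1+s-\Delta_\eps)^{-1}}_{L^\infty\to L^\infty}
\le p(s)\qquad\forall s\ge s_*.
\]
In particular, $\abs{\chi_s-(1+s)^{-1}}\le p(s)$.
\end{thm}

The parameter in \cite{BD} is $t=1/s$. Uniformity for masses in a bounded
interval follows from the statement at its two endpoints, by Griffiths'
inequality.

\subsection{Local a priori bounds}
Let $\cD=(0,1)\times(-1,1)^3$. Given a smooth $\zeta$ and constants
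$C_1,C_2$, consider
\begin{equation}\label{eq:loc}
(\partial_t-\Delta)u=-u^3+(3C_1-9C_2)u+\zeta\qquad\text{in }\cD,
\end{equation}
with no boundary condition. Let $Z,Y_2,Y_3$ be smooth functions satisfying,
in $\cD$,
\[
(\partial_t-\Delta)Z=\zeta,\qquad(\partial_t-\Delta)Y_i=Z_i,\qquad
\text{where } Z_2=Z^2-C_1,\quad Z_3=Z^3-3C_1Z.
\]
For $0<\alpha<1$, $[\cdot]_\alpha$ denotes the parabolic H\"older seminorm.
For $\alpha<0$ and a family of functions $\tau_z$ indexed by a base point
$z=(t_z,x_z)$, put
$[\tau]_\alpha=\sup_{z\in\cD}\sup_{r\le1}r^{-\alpha}\abs{\tau_z*\Psi_r(z)}$,
where $\Psi_r$ is the parabolically rescaled mollifier of \cite{MoW}. The
\emph{tree norms} are the nine quantities
\begin{gather*}
[Z]_{-\frac12-\kappa},\quad[Z_2]_{-1-2\kappa},\quad[Z_3]_{-\frac32-3\kappa},
\quad[Y_2]_{1-2\kappa},\quad[Y_3]_{\frac12-3\kappa},\quad
[(x-x_z)Z_2]_{-2\kappa},\\
[(Y_2-Y_2(z))Z_2-C_2]_{-4\kappa},\quad[(Y_3-Y_3(z))Z]_{-4\kappa},\quad
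[(Y_3-Y_3(z))Z_2-3C_2Z]_{-\frac12-5\kappa}.
\end{gather*}
Each is homogeneous, of some degree $n\in\{1,\dots,5\}$, under
$(\zeta,C_1,C_2)\mapsto(\sigma\zeta,\sigma^2C_1,\sigma^4C_2)$.

\begin{thm}\label{thm:MW}
\begin{itemize}
\item[(a)] If all tree norms are at most $2$, then for every compact
$K\subset\cD$ and every smooth solution $u$ of \eqref{eq:loc}, the supremum
of $\abs{u-Z}$ and the seminorm $[u-Z+Y_3]_{3/4}$ on $K$ are bounded by a
constant depending only on $K$.
\item[(b)] If $\zeta=\xi_\delta$ and $C_i=c_i(\delta)$, one can choose
$Z,Y_2,Y_3$, depending only on the noise in a fixed bounded neighbourhood of
$\cD$, so that a tree norm of degree $n$ exceeds $y^n$ with probability at
most $Ce^{-cy^2}$, uniformly in $\delta\le1$.
\end{itemize}
\end{thm}

The supremum bound in (a) is the theorem of Moinat and Weber
\cite[Theorem~2.1]{MoW}. The H\"older bound then follows from the local
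Schauder estimate of \cite[\S4]{MoW}, which controls this seminorm by the
tree norms and an upper bound for $\abs{u-Z}$. For (b) see
\cite[\S10]{Hai} and \cite[Remark~2.2]{MoW}.

\section{Auxiliary results}\label{sec:aux}

\subsection{Inequalities for the conditional measures}
We start with two bounds on moments.

\begin{lemma}\label{lm:var}
For all $S$, $b$ and $y\in S$, the variance of $\phi_y$ under
$\gamma_S^{0,b}$ is at most $C/\eps$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:corr}(a) it is enough to bound $\mu^\eps(\phi_0^2)$.
Integration by parts, translation invariance and Griffiths' inequality
$\mu^\eps(\phi_x\phi_0^3)\ge\mu^\eps(\phi_x\phi_0)\mu^\eps(\phi_0^2)$ give
\[
1=\mu^\eps\bigl(\ip{\phi}{1}D_0U\bigr)
=\mu^\eps\bigl(\ip{\phi}{1}(\lambda\phi_0^3+a\phi_0)\bigr)
\ge\bigl(\lambda\mu^\eps(\phi_0^2)+a\bigr)\chi_0.
\]
Since $p$ is integrable, there is a fixed $s$ with $(1+s)p(s)\le1/2$, whence
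$\chi_0\ge\chi_s\ge c$. The claim follows from $\abs{a}\le C/\eps$.
\end{proof}

\begin{lemma}\label{lm:mag}
There exist $s_0$ and $L_0$ with the following property. For $L\ge L_0$,
$s_1\ge s_0$, and $\eps$ small enough depending on $L$ and $s_1$, the mean
in the constant field $s^2$ satisfies $M_\Lambda^s(s^2)\le s/4$ for all
$s\in[s_0,s_1]$.
\end{lemma}
\begin{proof}
Fix a nonzero $\psi\in C_c^\infty(\R^3)$ with $0\le\psi\le1$ and
$\int\psi(1-\psi)\le\frac1{50}\int\psi$, and denote its cell averages by the
same symbol. By Theorem~\ref{thm:corr}(a),(c), for every $s'\le s$,
\begin{equation}\label{eq:mag}
M_\Lambda^s(s^2)\int\psi\le\ip{\psi}{M_\Lambda^0(s^2\psi)}
+s^2\ip{\psi}{\Sigma_\Lambda^{s'}(0)(1-\psi)}.
\end{equation}
Choose $s'\in[s/2,s]$ with $sp(s')\le2\int_{s/2}^sp$. The resolvent
$G=(1+s'-\Delta_\eps)^{-1}$ satisfies $(1+s')G\psi=\psi+G\Delta_\eps\psi$.
Hence, by Theorem~\ref{thm:BD}, the last term in \eqref{eq:mag} is at most
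\[
2s\ip{\psi}{1-\psi}+4\norm{\Delta_\eps\psi}_{L^1}+s^2p(s')\int\psi
\le\frac s8\int\psi
\]
for large $s$ and small $\eps$.

Let $\Gamma(h)=\log\mu^\eps(e^{h\ip{\phi}{\psi}})$. This function is convex
and nonnegative, so the first term on the right of \eqref{eq:mag} equals
$\Gamma'(s^2)\le\Gamma(2s^2)/s^2$. By Theorem~\ref{thm:corr}(a),
$\Gamma(h)\le h^2\chi_0\norm{\psi}^2/2$, which gives uniform integrability
for fixed $L$. Therefore $\Gamma$ converges locally uniformly, as
$\eps\to0$, to the corresponding function for $\mu_L$. The latter is at most
$C(1+\abs{h}^{4/3})$ by Theorem~\ref{thm:WP}(b). The first term is thus at
most $Cs^{2/3}$, and it suffices to take $s_0$ large.
\end{proof}

The two inequalities we need will first be proved for a smoothed measure.
They are then transferred by the heat-flow transport of Kim and Milman
\cite{KM}; cf.\ \cite{Sh} for its use in field theory and \cite{BD} for the
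underlying Hessian bound. Fix $\gamma=\gamma_S^{0,b}$. For $s>0$ let
$\pi_s=e^{-V_s(y)}\,dy$ be the convolution of $\gamma$ with the Gaussian
measure proportional to $e^{-s\norm{y}^2/2}\,dy$. Direct differentiation
gives
\begin{equation}\label{eq:V}
DV_s(y)=sy-sM_S^s(b+sy),\qquad D^2V_s(y)=s-s^2\Sigma_S^s(b+sy).
\end{equation}

\begin{lemma}\label{lm:tr}
For $s'>s>0$ there is a smooth map that sends $\pi_s$ to $\pi_{s'}$ and
whose derivative has norm at most
\[
\exp\Bigl(\frac12\int_s^{s'}
\bigl(\norm{\Sigma_S^r(0)}_{L^\infty\to L^\infty}-r^{-1}\bigr)\,dr\Bigr)
\]
on every $L^q(S)$, $1\le q\le\infty$.
\end{lemma}
\begin{proof}
The measures $\pi_r$ solve the heat equation in the variable $1/r$, so they
are transported by the flow of $dy/dr=-DV_r(y)/(2r^2)$. By \eqref{eq:V} this
vector field is globally Lipschitz, with derivative
$\frac12(\Sigma_S^r(b+ry)-r^{-1})$. Apply Theorem~\ref{thm:corr}(a) and
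Gronwall's inequality.
\end{proof}

\begin{prop}\label{prop:LSI}
Let $L\ge L_0$ and $s_1\ge1$, and let $\eps$ be small enough depending on
them. For every $\gamma=\gamma_S^{0,b}$, $s\in[1,s_1]$, and regular $h$ with
$\inf h>0$,
\[
\Ent_\gamma(h):=\int h\log\frac{h}{\gamma(h)}\,d\gamma
\le\frac1s\int\frac{\norm{Dh}^2}{h}\,d\gamma+Cs^3\abs{S}\,\gamma(h).
\]
The constant $C$ does not depend on $s_1$, $S$ or $b$.
\end{prop}
\begin{proof}
Enlarge $s_0$ so that $s_0\ge s_*$ and $\int_{s_0}^\infty p\le1$, and let
$s$ be in the range of Lemma~\ref{lm:mag}. By Theorem~\ref{thm:corr}(d) the
mean is a concave function of a constant nonnegative field, and it vanishes
at zero. Hence $\Sigma_\Lambda^s(s^2)$ has norm at most
$M_\Lambda^s(s^2)/s^2\le1/(4s)$. Moreover, for $z\ge0$,
\[
M_\Lambda^s(z)\le M_\Lambda^s(s^2+z)\le s/4+\Sigma_\Lambda^s(s^2)z.
\]
Taking $z=s\abs{y-y'}/2$ and using Theorem~\ref{thm:corr}(b),(c), we get
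\[
\norm{M_S^s(b+sy)-M_S^s(b+sy')}\le\frac s2\abs{S}^{1/2}+\frac14\norm{y-y'}.
\]
By \eqref{eq:V} and integration along a segment,
\begin{align*}
V_s(y')-V_s(y)-\ip{DV_s(y)}{y'-y}
&\ge\frac{3s}8\norm{y'-y}^2-\frac{s^2}2\abs{S}^{1/2}\norm{y'-y}\\
&\ge\frac s4\norm{y'-y}^2-\frac{s^3}2\abs{S}.
\end{align*}
We now argue as in \cite{CE}. Assume $\pi_s(h)=1$, and let $\Theta$ be the
Brenier map from $h\pi_s$ to $\pi_s$. The last inequality and the
displacement convexity of the entropy relative to Lebesgue measure yield
\begin{align*}
\Ent_{\pi_s}(h)&\le\int\Bigl(\ip{D\log h}{y-\Theta(y)}
-\frac s4\norm{y-\Theta(y)}^2\Bigr)h\,d\pi_s+\frac{s^3}2\abs{S}\\
&\le\frac1s\int\frac{\norm{Dh}^2}h\,d\pi_s+\frac{s^3}2\abs{S}.
\end{align*}
By Theorem~\ref{thm:BD} the map of Lemma~\ref{lm:tr} is $2$-Lipschitz. The
inequality therefore holds for every $\pi_{s'}$, $s'>s$, with $4/s$ in place
of $1/s$. Letting $s'\to\infty$, it holds for $\gamma$. Finally, replace $s$
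by $4s_0s$.
\end{proof}

The second inequality is an asymmetric covariance estimate, in the spirit of
\cite{CCL}. As in \cite[\S6]{MS}, an $L^1$ bound on a linearized flow gives
an $L^\infty$ bound on a gradient, which can be paired with a field
controlled only in $L^1$.

\begin{prop}\label{prop:cov}
Let $R\ge1$, $L>2R+2$, $S=Q_R$ and $\gamma=\gamma_S^{0,b}$. There is a
constant $C_R$, independent of $\eps$, $L$ and $b$, such that for all
regular $f$ and $h$
\[
\abs{\Cov_\gamma(f,h)}\le C_R\,\sup_\phi\norm{Df(\phi)}_{L^\infty(S)}
\int\norm{Dh}_{L^1(S)}\,d\gamma.
\]
\end{prop}
\begin{proof}
By Griffiths' inequality, $\Sigma_S^0(0)$ is dominated by the covariance on
a fixed torus containing $S$, with a fixed, sufficiently low mass. Hence all
the operators $\Sigma_S^r(b')$ have norm at most some $K_R$ on every $L^q$.
Let $s=\min(s_*,1/(2K_R))$, and let $\Pi_t$ be the Langevin semigroup of
$\pi_s$. By \eqref{eq:V}, its linearized flow has norm at most $e^{-st/2}$
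on $L^1(S)$. By duality,
$\norm{D\Pi_tf}_{L^\infty}\le e^{-st/2}\sup\norm{Df}_{L^\infty}$. The
identity
\[
\Cov_{\pi_s}(f,h)=\int_0^\infty\!\!\int\ip{D\Pi_tf}{Dh}\,d\pi_s\,dt
\]
proves the claim for $\pi_s$, with constant $2/s$. The derivatives of the
maps in Lemma~\ref{lm:tr} are bounded on $L^1$ and $L^\infty$ by
$\exp(s_*K_R+\int p)$, uniformly in $s'$. Compose with these maps and let
$s'\to\infty$.
\end{proof}

\subsection{Speed of propagation}
We first prove a deterministic estimate, using the exponential transformation
of \cite{JP}.

\begin{lemma}\label{lm:contr}
There exist $A\ge1$ and $t_0\in(0,1/4)$ with the following property. If the
tree norms are at most $2$, then the difference $\rho=u-\tilde u$ of two
smooth solutions of \eqref{eq:loc} satisfies, with $I=[1/2,1/2+t_0]$,
\[
\sup_{I\times Q_{1/2}}\abs\rho\le A,\qquad
\sup_{I\times Q_{1/4}}\abs\rho\le A\sup_{\{1/2\}\times Q_{1/2}}\abs\rho
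+\frac14\sup_{I\times Q_{1/2}}\abs\rho.
\]
\end{lemma}
\begin{proof}
The first bound is contained in Theorem~\ref{thm:MW}(a). Subtracting
constants, we may assume that $Y_2$ and $Y_3$ are bounded on $\cD$ by an
absolute constant. Put $v=u-Z$ and $\tilde v=\tilde u-Z$. Then
$w=e^{3Y_2}\rho$ solves
\begin{equation}\label{eq:lin}
(\partial_t-\Delta)w=-6\nabla Y_2\cdot\nabla w+qw,
\end{equation}
where
$q=9(\abs{\nabla Y_2}^2-C_2)-3Z(v+\tilde v)-(v^2+v\tilde v+\tilde v^2)$ and
$\abs{\nabla Y_2}$ is the Euclidean norm. In the rest of this proof
$C^\alpha$ denotes the parabolic H\"older--Besov space. The identities
\begin{align*}
\abs{\nabla Y_2}^2-C_2&=(Y_2-Y_2(z))Z_2-C_2
-\tfrac12(\partial_t-\Delta)(Y_2-Y_2(z))^2,\\
Zv&=Z(v+Y_3)-Z(Y_3-Y_3(z))-Y_3(z)Z,
\end{align*}
tested against mollifiers based at $z$, show that $q$ is locally bounded in
$C^{-3/5}$. Here $Z(v+Y_3)$ is a Young product, controlled by
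Theorem~\ref{thm:MW}(a). Also, $\nabla Y_2$ is locally bounded in
$C^{-1/8}$.

Multiply both coefficients of \eqref{eq:lin} by a smooth cutoff supported in
$\cD$ and equal to one on $[1/2,3/4]\times Q_{1/2}$. By Young's product
estimate, the right-hand side becomes a bounded operator from $C^{5/4}$ to
$C^{-3/5}$. By Schauder's estimate, the Duhamel integral over $I$ maps
$C^{-3/5}$ to $C^{5/4}$ with a norm that tends to zero with $t_0$.

Let $w_1$ and $w_2$ solve the cut-off equation on $I\times\R^3$, with
$w_1(1/2)=1$ and with $w_2(1/2)$ a fixed smooth function with values in
$[0,1]$, equal to $0$ on $Q_{1/4}$ and to $1$ outside $Q_{1/2}$. Given
$\beta\in(0,1/2)$, the preceding bounds imply
$\abs{w_i-w_i(1/2)}\le\beta$ if $t_0$ is small. The coefficients are smooth,
so the comparison principle gives $w_i\ge0$ and
\[
\abs w\le w_1\sup_{\{1/2\}\times Q_{1/2}}\abs w
+2w_2\sup_{I\times Q_{1/2}}\abs w\qquad\text{on }I\times Q_{1/2}.
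\]
On $I\times Q_{1/4}$ we have $w_1\le2$ and $w_2\le\beta$. Since
$e^{\pm3Y_2}$ is bounded, it suffices to take $\beta$ small.
\end{proof}

\begin{prop}\label{prop:speed}
There is $c_0>0$ such that the following holds for every $g\in\cC$ and all
$r\ge r_0(g)$. Let $s\ge1$, and let $X,\tilde X$ be solutions on $\T_L$ with
the same initial datum, driven by white noises that are independent of the
datum and coincide outside $(s,\infty)\times(\T_L\setminus Q_r)$. Then
\[
\E\abs{g(X_{s+t})-g(\tilde X_{s+t})}^2\le Cr^{-4}
\qquad\text{for }0\le t\le c_0r/\log r.
\]
\end{prop}
\begin{proof}
We may assume $r<L/2$. Let $\ell=(N\log r)^{-1}$, with $N$ a large constant,
and let $\delta\le\ell$. The function
$u(t,x)=\sqrt\lambda\,\ell X^\delta(\ell^2t,\ell x)$ solves \eqref{eq:loc}
with
\[
\zeta=\sigma\xi'_{\delta/\ell},\qquad\sigma^2=2\lambda\ell,\qquad
C_1=\sigma^2c_1(\delta/\ell),\qquad C_2=\sigma^4c_2(\delta/\ell)+O(\ell),
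\]
where $\xi'$ is a white noise. The error $O(\ell)$ is uniform in $\delta$ by
the asymptotics of $c_1$ and $c_2$. The function $\tilde u$ built from
$\tilde X^\delta$ solves the same equation on
$(0,\infty)\times Q_{(r-1)/\ell}$, and it equals $u$ up to time
$s'=(s-\delta^2)/\ell^2$.

Let $I_i=[s'+(i-1)t_0,s'+it_0]$ for
$0\le i\le n:=\lceil(t+1)/(t_0\ell^2)\rceil$, and let
$k=\lfloor r/(2\ell)\rfloor$. Consider the translates of $\cD$ that carry
$I\times\{0\}$ to $I_i\times\{x\}$, for $1\le i\le n$ and
$x\in\frac12\Z^3\cap Q_k$. For large $r$ there are at most $r^5$ of them. By
Theorem~\ref{thm:MW}(b) and homogeneity, on each translate all tree norms
are at most $2$, except with probability $Ce^{-c/\ell}=Cr^{-cN}$. Fix $N$ so
that the total exceptional probability is at most $Cr^{-4}$.

Outside the exceptional event put
$a_{i,j}=\sup_{I_i\times Q_j}\abs{u-\tilde u}$. Then $a_{0,j}=0$, and
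Lemma~\ref{lm:contr} gives
\[
a_{i,k}\le A,\qquad a_{i,j}\le Aa_{i-1,j+1}+\tfrac14a_{i,j+1}
\quad(1\le i\le n,\ j<k).
\]
Thus $b_j=\max_{i\le n}(4A)^{-i}a_{i,j}$ satisfies $b_j\le b_{j+1}/2$, so
that $a_{i,j}\le A(4A)^n2^{j-k}$. If $c_0$ is small, the assumption on $t$
ensures $(4A)^n\le2^{k/4}$. Taking $j=\lfloor k/2\rfloor$ and undoing the
scaling, we obtain $\abs{X^\delta_{s+t}-\tilde X^\delta_{s+t}}\le e^{-r}$ on
$Q_{r/5}$ for large $r$. This proves the estimate for $X^\delta$ and
$\tilde X^\delta$, and we conclude letting $\delta\to0$.
\end{proof}

\section{Entropy production and probability current}\label{sec:ent}
In this section we fix $L\ge L_0$ and $F\in\cC$ with $\inf F>0$, and we
start \eqref{eq:lat} from the law proportional to $F\mu^\eps$. The law of
$X^\eps_t$ is then $\nu_t=h_t\mu^\eps$, where $h_t=P_t^\eps F/\mu^\eps(F)$
is regular and bounded away from zero. How small $\eps$ must be will depend
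on $L$ and $F$, but the constants will not.

\subsection{Local entropy production}
For $S\subseteq\Lambda$ let $h_{t,S}$ be the conditional expectation of
$h_t$ under $\mu^\eps$ given the field outside $S$, and define
\[
H_t(S)=\int\log\frac{h_t}{h_{t,S}}\,d\nu_t,\qquad
I_t(S)=\int\norm{1_SD\log h_t}^2\,d\nu_t.
\]
For $y\in S$, the increment $\nabla_yH_t(S)=H_t(S)-H_t(S\setminus\{y\})$ is
the $\nu_t$-average of the relative entropy between the conditional laws of
$\phi_y$ under $\nu_t$ and $\mu^\eps$, given the field outside $S$. In
particular $H_t$ is increasing in $S$, and
\[
0\le H_t(S)\le H_t(\Lambda)\le\bar H:=1+\log(\sup F/\inf F).
\]

\begin{lemma}\label{lm:flux}
For every $S\subseteq\Lambda$,
\[
\frac d{dt}H_t(S)\le-I_t(S)+\frac C\eps
\sum_{x\notin S,\ y\in S,\ x\sim y}
\bigl(I_t(\{x\})\,\nabla_yH_t(S)\bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $v=D\log h_t$. Since $h_t$ and $h_{t,S}$ have integral one, integration
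by parts gives
\[
\frac d{dt}H_t(S)=-\int\norm v^2\,d\nu_t+\int\ip{v}{D\log h_{t,S}}\,d\nu_t.
\]
For $x\in S$ we have $D_xh_{t,S}=0$. For $x\notin S$, the only part of
$D_xU$ that depends on the field in $S$ is
$-\eps^{-2}\sum_{y\in S,\,y\sim x}\phi_y$. Differentiating the conditional
expectation we find
\[
D_x\log h_{t,S}=\nu_t(v_x\,|\,\phi_{S^c})
+\eps^{-2}\sum_{y\in S,\,y\sim x}d_y,\qquad
d_y=\nu_t(\phi_y\,|\,\phi_{S^c})-\mu^\eps(\phi_y\,|\,\phi_{S^c}).
\]
Conditional expectation is a contraction on $L^2(\nu_t)$, hence
\[
\frac d{dt}H_t(S)\le-I_t(S)+\eps\sum_{x\notin S,\ y\in S,\ x\sim y}
\norm{v_x}_{L^2(\nu_t)}\norm{d_y}_{L^2(\nu_t)}.
\]
Here $\norm{v_x}^2_{L^2(\nu_t)}=\eps^{-3}I_t(\{x\})$. Since
Lemma~\ref{lm:var} holds for all external fields, the centred
logarithmic moment generating function of $\phi_y$ under $\gamma_S^{0,b}$ is
at most $Cz^2/\eps$ at every $z\in\R$. The entropy inequality, optimized
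over $z$, then gives
$\norm{d_y}^2_{L^2(\nu_t)}\le C\eps^{-1}\nabla_yH_t(S)$.
\end{proof}

\begin{thm}\label{thm:diss}
If $\eps$ is small enough, then for all $R\ge1$ and $T\ge1$
\[
\int_1^TI_t(Q_R)\,dt\le C(R^3+RT).
\]
\end{thm}
\begin{proof}
\textsl{Step 1.} We construct a decreasing family of random sets
$(S_\theta)_{\theta\ge0}$, independent of the dynamics. Let
$\theta_0=\eps/R$. Put $S_\theta=\Lambda$ for $\theta<\theta_0$ and
$S_{\theta_0}=Q_{40R}$. Attach to the sites independent Poisson clocks of
rate $1/\theta_0$. After time $\theta_0$, a site of $S_\theta$ is removed
when its clock rings, provided it has a neighbour outside $S_\theta$. Let
$\tau_x\in[\theta_0,\infty]$ be the removal time of $x$.

We need two properties of this process. First,
\begin{equation}\label{eq:er1}
\mathbb P(\tau_x>1)\ge1/2\qquad\forall x\in Q_R.
\end{equation}
Indeed, if $\tau_x\le1$, there is a self-avoiding path of $n\ge39/\theta_0$
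sites ending at $x$ whose clocks ring in order during $[0,1]$. This has
probability at most
\[
\sum_{n\ge39/\theta_0}\frac{6^n\theta_0^{-n}}{n!}
\le\sum_{n\ge39}(6e/39)^n<\frac12.
\]
Second, if $x\sim y$, then $\tau_y\le\tau_x+\theta_0\mathsf e$, with
$\mathsf e$ a standard exponential variable independent of $\tau_x$. As
$\theta_0\le\tau_x$, we obtain
\begin{equation}\label{eq:er2}
\frac1{\theta_0}\E\int_0^1\theta^{k+1}1_{\{\tau_x\le\theta<\tau_y\}}\,d\theta
\le\E\bigl[\mathsf e(1+\mathsf e)^{k+1}\bigr]\,\E(\tau_x\wedge1)^{k+1}.
\end{equation}

\textsl{Step 2.} Let $G_t(\theta)=\E H_t(S_\theta)$ and
\[
\cH_k(t)=\int_0^1\theta^kG_t(\theta)\,d\theta,\qquad
\cI_k(t)=\int_0^1\theta^k\,\E I_t(S_\theta)\,d\theta
=\sum_xI_t(\{x\})\frac{\E(\tau_x\wedge1)^{k+1}}{k+1}.
\]
We claim that, for some constant $B\ge1$,
\begin{equation}\label{eq:DG}
\cH_k'\le-\tfrac12\cI_k+BR^{-2}\cH_{k-2},\qquad k=8,10.
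\end{equation}
Apply Lemma~\ref{lm:flux} to $S_\theta$. The sum there is empty for
$\theta<\theta_0$. For $\theta>\theta_0$ and any $\alpha>0$, each of its
terms, including the factor $C/\eps$, is at most
\[
\frac1{\theta_0}\Bigl(\alpha\theta\,I_t(\{x\})
+\frac{C}{\alpha\theta R^2}\nabla_yH_t(S_\theta)\Bigr).
\]
Multiply by $\theta^k$, sum, take expectations and integrate in $\theta$. By
\eqref{eq:er2} the first terms contribute at most $\cI_k/2$, if $\alpha$ is
a small absolute constant. For the second terms, the definition of the
process gives
\[
-\partial_\theta G_t(\theta)=\frac1{\theta_0}\,
\E\sum_{y\in\partial S_\theta}\nabla_yH_t(S_\theta),\qquad\theta>\theta_0,
\]
where $\partial S$ is the set of sites of $S$ with a neighbour outside $S$.
Their contribution is therefore at most
$CR^{-2}\int_{\theta_0}^1\theta^{k-1}(-\partial_\theta G_t)\,d\theta$. Since
$G_t$ is nonnegative and nonincreasing on $[0,1]$, integration by parts
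bounds this by $CR^{-2}\cH_{k-2}$. This proves \eqref{eq:DG}.

\textsl{Step 3.} We show that
\begin{equation}\label{eq:H8}
\cH_8(t)\le CR^3\qquad\forall t\ge1.
\end{equation}
Let $\theta_1=\bar H^{-1/7}$, $\eps\le\theta_1$ and $\sigma\in[1,\bar H]$.
Proposition~\ref{prop:LSI}, applied conditionally on the field outside $S$,
gives $I_t(S)\ge sH_t(S)-Cs^4\abs S$. For $\theta\in[\theta_1,1]$ we use it
with $s=2(B\theta^{-2}+\sigma)$. These values of $s$ are bounded in terms of
$\bar H$ alone, so this is legitimate for small $\eps$. Since
$\abs{S_\theta}\le CR^3$, we get
\[
\tfrac12\theta^8\,\E I_t(S_\theta)
\ge(B\theta^6+\sigma\theta^8)G_t(\theta)-C\sigma^4R^3.
\]
On the remaining interval,
$\int_0^{\theta_1}(B\theta^6+\sigma\theta^8)G_t\,d\theta\le B+\sigma$. Hence,
by \eqref{eq:DG}, the function $y=\cH_8/R^3\le\bar H$ satisfies
\[
y'\le-\sigma y+C'\sigma^4\qquad\forall\sigma\in[1,\bar H],
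\]
with $C'\ge1$ independent of $\bar H$. When $y\ge2C'$ we may choose
$\sigma=(y/2C')^{1/3}$, which gives $y'\le-cy^{4/3}$. Thus $y(t)\le C$ for
$t\ge1$, regardless of $y(0)$.

Finally, integrate \eqref{eq:DG} with $k=10$ over $[1,T]$. By
\eqref{eq:H8} and $\cH_{10}\le\cH_8$, we have
$\int_1^T\cI_{10}\le C(R^3+RT)$. By \eqref{eq:er1},
$I_t(Q_R)\le22\,\cI_{10}(t)$.
\end{proof}

\subsection{Decay of the current}
The probability current at time $t$ is the vector measure $-Dh_t\,\mu^\eps$.
For a regular $f$ with $Df\ge0$, we measure its size by
\[
J_t(f)=\int\ip{\abs{Dh_t}}{Df}\,d\mu^\eps
=\int\ip{\abs{D\log h_t}}{Df}\,d\nu_t.
\]
The next lemma rests on the positivity of the linearized flow, which also
underlies the representation of correlations in \cite{HeSj}.

\begin{lemma}\label{lm:kato}
If $f$ is regular and $Df\ge0$, then $DP^\eps_\tau f\ge0$ and
$J_{t+\tau}(f)\le J_t(P^\eps_\tau f)$ for all $t,\tau\ge0$.
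\end{lemma}
\begin{proof}
Let $K_\tau$ solve $K'=-D^2U(X^\eps)K$ with $K_0$ the identity, so that
$DP_\tau^\eps f(\phi)=\E_\phi[K_\tau^*Df(X^\eps_\tau)]$. The off-diagonal
entries of $D^2U$ are nonpositive, hence $K_\tau\ge0$ entrywise. This gives
the first assertion. Since $D^2U$ is symmetric, reversing the path on
$[0,\tau]$ replaces $K_\tau$ by $K_\tau^*$. The process with initial law
$\mu^\eps$ is reversible, and $h_{t+\tau}=P^\eps_\tau h_t$. Therefore
\begin{align*}
J_{t+\tau}(f)
&\le\E_{\mu^\eps}\ip{K_\tau^*\abs{Dh_t}(X^\eps_\tau)}{Df(X^\eps_0)}\\
&=\E_{\mu^\eps}\ip{\abs{Dh_t}(X^\eps_0)}{K_\tau^*Df(X^\eps_\tau)}
=J_t(P_\tau^\eps f).\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{thm:cur}
Let $g\in\cC_\uparrow$ and $t\ge0$. There are $C$ and $T_0$, independent of
$L$ and $F$, such that for $T\ge T_0$
\[
\limsup_{\eps\to0}\,\sup_{0\le u\le t}\,
\frac1T\int_T^{2T}J_s(P_u^\eps g)\,ds\le\frac C{\sqrt{\log\log T}}.
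\]
\end{thm}
\begin{proof}
Let $N=\lfloor\frac13\log_2T\rfloor$, and consider $n=2^j$ with
$\sqrt N\le j\le N$. For large $T$ we have $t\le n$ and $2n\le T-1$. By
Lemma~\ref{lm:kato}, $\tau\mapsto J_{s-\tau}(P_\tau^\eps g)$ is
nondecreasing. The supremum in the statement is therefore at most
\[
a_j=\frac1{nT}\int_T^{3T}\!\!\int_n^{2n}J_{s-\tau}(P_\tau^\eps g)\,d\tau\,ds
\]
for each such $j$. For $S\subseteq\Lambda$ set
\[
e_j(S)=\frac1T\int_T^{3T}\!\!\int_n^{2n}
\E\norm{1_SDP_\tau^\eps g(X^\eps_{s-\tau})}^2\,d\tau\,ds.
\]
The quantity $a_j$ is a sum over lattice sites. By the Cauchy--Schwarz
inequality and Theorem~\ref{thm:diss}, the sites of a set $S\subseteq Q_r$,
$r\ge1$, contribute at most
\begin{equation}\label{eq:CS}
C\bigl(2^{-j}e_j(S)\,(r+r^3/T)\bigr)^{1/2}.
\end{equation}
To estimate $e_j$ we use It\^o's formula in the form
\begin{equation}\label{eq:ito}
g(X^\eps_s)=P_s^\eps g(X^\eps_0)
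+\sqrt2\int_0^s\ip{DP^\eps_{s-u}g(X^\eps_u)}{dW^\eps_u}.
\end{equation}
The intervals $(2^j,2^{j+1})$ are disjoint, so It\^o's isometry gives
\begin{equation}\label{eq:bessel}
\sum_je_j(\Lambda)\le\sup g^2.
\end{equation}

Next, let $r_j=Kj2^j$, with $K$ so large that
$2^{j+1}\le c_0(r-1)/\log(r-1)$ for all $r\ge r_j$ and all large $j$. We
claim that
\begin{equation}\label{eq:tail}
\limsup_{\eps\to0}e_j(\Lambda\setminus Q_r)\le Cr^{-4}\qquad\forall r\ge r_j.
\end{equation}
Fix $s\in[T,3T]$. Let $\tilde X^\eps$ have the same initial datum as
$X^\eps$, with $\xi$ replaced by an independent copy on
$(s-2n,\infty)\times(\T_L\setminus Q_{r-1})$. Put
\[
\mathcal M=\sqrt2\int_{s-2n}^s
\ip{1_{\Lambda\setminus Q_r}DP^\eps_{s-u}g(X^\eps_u)}{dW^\eps_u}.
\]
The Brownian increments driving $\mathcal M$ involve only the part of $\xi$
that has been replaced. They remain Brownian when the filtration is enlarged
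by $\tilde X^\eps$, so $\E[\mathcal Mg(\tilde X^\eps_s)]=0$. On the other
hand, $\E[\mathcal Mg(X^\eps_s)]=\E\mathcal M^2$ by \eqref{eq:ito}. It
follows that
\[
\E\mathcal M^2\le\E\abs{g(X^\eps_s)-g(\tilde X^\eps_s)}^2.
\]
The initial laws converge weakly on $E_L$. By Skorokhod's representation,
Theorem~\ref{thm:lat} and Proposition~\ref{prop:speed}, the right-hand side
has a limit not exceeding $Cr^{-4}$. Dominated convergence in $s$ proves
\eqref{eq:tail}.

Decompose $\Lambda$ into $Q_{r_j}$ and the finitely many nonempty shells
$Q_{2r}\setminus Q_r$, $r=2^kr_j$, $k\ge0$. For large $T$ we have
$r_j^2\le T$. Then \eqref{eq:CS} and \eqref{eq:tail} yield, as $\eps\to0$,
\[
a_j\le C\bigl(j\,e_j(\Lambda)\bigr)^{1/2}+C2^{-j}+o(1).
\]
Since $\sum_{\sqrt N\le j\le N}1/j\ge c\log N$, by \eqref{eq:bessel} there
is, for each $\eps$, an index $j$ in this range with
$j\,e_j(\Lambda)\le C/\log N$. This completes the proof.
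\end{proof}

\section{Invariant measures}\label{sec:inv}
We return to the semigroup $(P_t)$ on $\R^3$. For a probability measure
$\nu$ on $E$, $f,g\in\cC$ and $t\ge0$, we call
$s\mapsto\E_\nu[f(X_s)g(X_{s+t})]$ a correlation function. We use the same
term for the approximating processes.

\begin{lemma}\label{lm:app}
Fix $\nu$, finitely many triples $(f,g,t)$, $T\ge1$ and $\eta>0$. For every
sufficiently large $L$ there is $F\in\cC$ with $\inf F>0$ such that, for all
small $\eps$, the corresponding correlation functions of the lattice process
of Section~\ref{sec:ent} differ from those of $X$ by less than $\eta$ in
$L^1([T,2T],ds/T)$.
\end{lemma}
\begin{proof}
We make four successive approximations. In each of them the correlation
functions converge pointwise and boundedly. They depend continuously on the
initial datum and $C_c^\infty$ is dense in $E$, so we may replace $\nu$ by a
measure with finite support in $C_c^\infty$. By Theorem~\ref{thm:WP}(c) we
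may then replace $\R^3$ by $\T_L$. Since $\mu_L$ has full support, every
probability measure on $E_L$ is a weak limit of measures with a density with
respect to $\mu_L$. These densities can be approximated in $L^1(\mu_L)$ by
elements of $\cC$ that are bounded away from zero. Finally we apply
Theorem~\ref{thm:lat}, together with Skorokhod's representation.
\end{proof}

\begin{thm}\label{thm:asym}
For all $f,g\in\cC_\uparrow$ and $t\ge0$ there is a constant $C$ such that,
for every probability measure $\nu$ on $E$ and every $T\ge3$,
\[
\frac1T\int_T^{2T}\abs[\Big]{\int_E\bigl(f\,P_tg-g\,P_tf\bigr)\,d(\nu P_s)}\,ds
\le\frac C{\sqrt{\log\log T}}.
\]
\end{thm}
\begin{proof}
We may assume that $T$ is large. On the lattice put $f_u=P^\eps_{t-u}f$ and
$g_u=P^\eps_ug$. Differentiating $\int f_ug_uh_s\,d\mu^\eps$ in $u$ and
integrating by parts, we obtain
\[
\int\bigl(f\,P^\eps_tg-g\,P^\eps_tf\bigr)h_s\,d\mu^\eps
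=-\int_0^t\!\!\int\ip{Dh_s}{f_uDg_u-g_uDf_u}\,d\mu^\eps\,du.
\]
As $Df_u\ge0$ and $Dg_u\ge0$, the absolute value of the right-hand side is
at most
\[
\int_0^t\bigl(\sup\abs f\,J_s(P^\eps_ug)+\sup\abs g\,J_s(P^\eps_uf)\bigr)\,du.
\]
The left-hand side is a difference of two correlation functions. The claim
follows from Theorem~\ref{thm:cur} and Lemma~\ref{lm:app}, because the
constants in the former do not depend on $L$ or $F$.
\end{proof}

We can now prove the main results. Recall that $\lambda>0$ and $m\in\R$ are
arbitrary.

\begin{thm}\label{thm:rev}
Every invariant probability measure $\nu$ of the $\Phi^4_3$ dynamics on
$\R^3$ is reversible, that is,
\[
\int_Ef\,P_tg\,d\nu=\int_Eg\,P_tf\,d\nu\qquad
\forall f,g\in L^2(E,\nu),\quad\forall t\ge0.
\]
If $\nu$ is ergodic, then $P_tf\to\nu(f)$ in $L^2(E,\nu)$ as $t\to\infty$,
for every $f\in L^2(E,\nu)$. Moreover, any probability measure $\nu'$ on $E$
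such that $\nu'P_\tau=\nu'$ for some $\tau>0$ is invariant.
\end{thm}
\begin{proof}
For invariant $\nu$ the integrand in Theorem~\ref{thm:asym} does not depend
on $s$, so it vanishes. The nonnegative elements of $\cC_\uparrow$ contain
the constant $1$, are closed under multiplication, and generate the Borel
$\sigma$-algebra of $E$. By the monotone class theorem the identity extends
to all bounded Borel functions, hence to $L^2(E,\nu)$.

The operators $P_t=P_{t/2}^2$ are thus nonnegative self-adjoint
contractions. By the spectral theorem they converge strongly to the
projection onto the invariant functions, which are constant if $\nu$ is
ergodic.

For $\nu'$ the integrand in Theorem~\ref{thm:asym} is continuous and
periodic in $s>0$, so it vanishes identically. Taking $s=\tau$ and $f=1$
gives $\nu'(P_tg)=\nu'(g)$ for all $g\in\cC_\uparrow$ and $t\ge0$.
\end{proof}

Since the $\Phi^4_3$ measure is singular with respect to the free field, we
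formulate the Gibbs property through the lattice. A probability measure on
$\R^\Lambda$ is \emph{Gibbs in $Q_R$} if its conditional law given the field
outside $Q_R$ is that of $\mu^\eps$. Equivalently, it is a finite-volume
Gibbs measure in $Q_R$ with a random boundary condition. We call a
probability measure $\nu$ on $E$ a \emph{limit Gibbs state} if the following
holds for all $R\ge1$, $\eta>0$ and $f_1,\dots,f_k\in\cC$: for every large
$L$, and every $\eps$ small enough depending on $L$, there is a measure
$\varrho$ that is Gibbs in $Q_R$ and satisfies
$\abs{\varrho(f_i)-\nu(f_i)}<\eta$ for all $i$.

\begin{thm}\label{thm:gibbs}
Every invariant probability measure of the $\Phi^4_3$ dynamics on $\R^3$ is
a limit Gibbs state.
\end{thm}
\begin{proof}
Let $\nu$ be invariant and $S=Q_R$. For the lattice process of
Section~\ref{sec:ent} set
\[
\bar\nu=\frac1T\int_T^{2T}\nu_s\,ds,\qquad
\varrho=\Bigl(\frac1T\int_T^{2T}h_{s,S}\,ds\Bigr)\mu^\eps.
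\]
The density of $\varrho$ depends only on the field outside $S$, so $\varrho$
is Gibbs in $Q_R$. By Proposition~\ref{prop:cov},
\[
\abs[\Big]{\int f_i(h_s-h_{s,S})\,d\mu^\eps}
=\abs[\Big]{\int\Cov_{\mu^\eps}(f_i,h_s\,|\,\phi_{S^c})\,d\mu^\eps}
\le C_R\int\norm{Dh_s}_{L^1(S)}\,d\mu^\eps.
\]
Take a nonnegative $\psi\in C_c^\infty(\R^3)$ equal to one on $Q_{R+1}$, and
let $g=\arctan\ip{\phi}{\psi}\in\cC_\uparrow$. Given $N$, choose $f_0\in\cC$
with values in $[0,1]$, equal to $1$ where $\abs{\ip\phi\psi}\ge N$ and to
$0$ where $\abs{\ip\phi\psi}\le N/2$. On the set $\abs{\ip\phi\psi}\le N$ we
have $(1+N^2)Dg\ge1_S$. On its complement we use the Cauchy--Schwarz
inequality. This gives
\[
\int\norm{Dh_s}_{L^1(S)}\,d\mu^\eps
\le(1+N^2)J_s(g)+\bigl(\abs S\,I_s(S)\,\nu_s(f_0)\bigr)^{1/2}.
\]
Averaging over $s$ and applying Theorems~\ref{thm:diss} and \ref{thm:cur},
we find that for large $T$ and small $\eps$
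\[
\abs{\bar\nu(f_i)-\varrho(f_i)}\le
C_R\Bigl(\frac{1+N^2}{\sqrt{\log\log T}}+\bar\nu(f_0)^{1/2}\Bigr),
\qquad1\le i\le k,
\]
with $C_R$ independent of $N$, $T$, $L$ and $F$.

Choose first $N$ so large that $\nu(f_0)$ is small, and then $T$ so large
that the first term is small. Since $\nu$ is invariant,
Lemma~\ref{lm:app} provides, for every large $L$, a function $F$ such that
$\bar\nu(f_i)$ is as close as we wish to $\nu(f_i)$, $0\le i\le k$, for all
small $\eps$. With these choices $\abs{\varrho(f_i)-\nu(f_i)}<\eta$ for
$1\le i\le k$.
\end{proof}

\begin{rmk}
We do not address the converse of Theorem~\ref{thm:gibbs}, nor the
classification of the Gibbs states themselves. Dimension three is borderline
for the proof, which depends on the divergence of $\sum1/j$ in the last step
of Theorem~\ref{thm:cur}.
\end{rmk}

\end{document}
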